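# Sharp asymptotics and convergence of blanket times for Markov chains without reversibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the first-order behaviour of the $\varepsilon$-blanket time of an arbitrary finite irreducible Markov chain in continuous time. The main result is a variational formula for the expected minimal local time. It has the sharp constant, is written in terms of resolvent matrices, and has an error that is uniform over all chains. It identifies the blanket time up to a factor $1+o(1)$ whenever the maximal hitting time is of smaller order. For the remaining chains we approximate the blanket time by a stopping time built from boundedly many local times. We also show that convergence of mean hitting times implies convergence of the chains and, under an entropy condition, of their blanket times for every $\varepsilon$. No isomorphism theorem is used.

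## 1 Introduction

The cover time of a finite Markov chain is the time it needs to see every state. Winkler and Zuckerman [19] asked for more. Their $\varepsilon$-blanket time is the first moment at which every state has received a fraction $\varepsilon$ of its stationary share of the elapsed time. It tells us how long a trajectory must be followed before no state is under-sampled. Many chains for which one asks this, such as a surfer on the web graph, are not reversible.

The existing theory relies on reversibility. Ding, Lee and Peres [10] used the Ray–Knight isomorphism to show that cover and blanket times of reversible chains are comparable to the squared expected maximum of the suitably normalized Gaussian free field. Ding [9] and Zhai [21] found the leading constant of the cover time when the maximal hitting time is negligible. When it is not, as on critical random graphs, the limits are random. There Andriopoulos [2] proved convergence of blanket times, using the scaling theory of resistance forms [5, 6]; see [3, 17] for later developments.

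Without reversibility one has Matthews' bounds [16] and the cover time upper bound of Ding and Anantharam [11]. Lehec [15] recovered part of [10] without Gaussian fields. We know of no earlier general result on the leading constant of the blanket time of a non-reversible chain.

That constant cannot be read from commute times. On the complete graph and on the directed cycle with $n$ vertices, all pairs of vertices have one and the same commute time $\kappa$. Elementary large deviation estimates give blanket times asymptotic to

$$\frac{\kappa\log n}{2(1-\sqrt\varepsilon)^2}\qquad\text{and}\qquad\frac{\kappa\log n}{\varepsilon-1-\log\varepsilon},\tag{1.1}$$

respectively. A general chain can mix these and other behaviours over unboundedly many scales. We show that two numbers per scale describe all the possibilities.

We now fix the framework. Let $X$ be an irreducible continuous-time chain on a finite set $V$, $|V|\ge2$, with generator $\mathsf Q$ and stationary law $\pi$. Let $\tau_y$ be the hitting time of $y$, and put
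$$H(x,y)=\mathbf E_x\tau_y,\qquad \kappa(x,y)=H(x,y)+H(y,x),\qquad t_{\rm hit}=\max H.$$
Balls and diameters refer to the metric $\kappa$. Define
$$L_t(x)=\frac1{\pi(x)}\int_0^t\mathbf 1_{\{X_s=x\}}\,ds,\qquad M_t=\min_{x\in V}L_t(x),$$
$$\tau_{\rm bl}(\varepsilon)=\inf\{t>0:M_t\ge\varepsilon t\},\qquad t_{\rm bl}(\varepsilon)=\max_x\mathbf E_x\tau_{\rm bl}(\varepsilon).$$
With $\sigma_o(t)=\inf\{s:L_s(o)>t\}$, our central quantity is
$$m_{A,o}(t)=\mathbf E_o\min_{x\in A}L_{\sigma_o(t)}(x).$$

To state the formula, rescale time so that $A$ has diameter at most 1. Let $\mu$ be a probability measure on $A$ and $x\in\operatorname{supp}\mu$. For integers $k\ge0$ set
$$G_k=\big(e^k\operatorname{diag}(\mu)-\operatorname{diag}(\pi)\mathsf Q\big)^{-1},$$
$$P_k(x,y)=e^kG_k(x,y)\mu(y),\qquad P_k^*(x,y)=e^kG_k(y,x)\mu(y).$$
The last two are Markov kernels. Let $g_k=G_k(x,x)$. Let $q_k$ and $\omega_k$ be the mean and the mean absolute deviation of
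$$\ell_x(a,b)=\frac{G_k(a,x)G_k(x,b)}{G_k(a,b)},\tag{1.2}$$
where $a\sim P_k^*(x,\cdot)$ and $b\sim P_k(x,\cdot)$ are independent.

Given a small $\delta$ and a large $T$, put $h_j=(1+\delta)^j\sqrt T$. Let $k_j$ be the first minimizer of $\omega_k$ among the integers in $[h_j,h_{j+1})$, and put
$$r_j=g_{\lceil h_j\rceil}+h_j^{-2},\qquad \bar\lambda_j=\delta^{-5}\sqrt{h_j/(Tr_j)}.$$
Define, by continuity where $\alpha\alpha'=0$,
$$F(\alpha,\alpha',\beta)=-\frac1\alpha\log\max\Big\{e^{-\alpha},\ 1-\frac{\alpha}{\beta+\alpha'/(1-e^{-\alpha'})}\Big\},$$
$$F_j(\lambda)=F\big(\lambda q_{k_j},\lambda q_{k_{j+1}},\lambda(g_{k_j}-g_{k_{j+1}})\big),\qquad \mathcal R_j(z,\chi)=\sup_{0<\lambda\le\bar\lambda_j}\Big(zF_j(\lambda)-\frac\chi\lambda\Big)_+.$$
Informally, $\mathcal R_j(z,\chi)$ is the level to which a local time $z$ can be lowered across the $j$-th scale on an event of probability $e^{-\chi}$. The entropy available up to that scale is $h_j$, so we set
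$$\psi_x(t)=\inf\Big\{\lim_jz_j:\ z_0=t,\ z_{j+1}=\mathcal R_j(z_j,\chi_j),\ \chi_j\ge0,\ \sum_{i\le j}\chi_i\le h_j\ \text{ for all }j\Big\}.$$
This function depends on $\mu$, $\delta$ and $T$.

**Theorem 1.1.** *There are universal constants $\delta_0$ and $C$, and for each $\delta\le\delta_0$ a number $T_0(\delta)$, with the following property. For every chain, every $A\subseteq V$ of diameter at most 1, every $o\in A$, and all $T\ge T_0(\delta)$ and $t\in[0,T]$,*
$$\Big|m_{A,o}(t)-\inf_\mu\sum_x\mu(x)\psi_x(t)\Big|\le C\delta T.$$

Fix any $o\in V$ and let $\theta(\varepsilon)=\inf\{t>0:m_{V,o}(t)\ge\varepsilon t\}$. Lemma 4.1 shows that $m_{V,o}(t)/t$ crosses the level $\varepsilon$ strictly, uniformly over chains. Hence Theorem 1.1, with $\delta\to0$ slowly, determines $\theta(\varepsilon)$ to first order whenever $\theta(\varepsilon)\gg t_{\rm hit}$.

**Theorem 1.2.** *For $\varepsilon,\eta\in(0,1)$ there is $C(\varepsilon,\eta)$ such that every chain satisfies*
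$$|t_{\rm bl}(\varepsilon)-\theta(\varepsilon)|\le\eta\,t_{\rm bl}(\varepsilon)+C(\varepsilon,\eta)\,t_{\rm hit}.$$
*Along any sequence of chains with $t_{\rm hit}=o(t_{\rm bl}(\varepsilon))$, we have $\tau_{\rm bl}(\varepsilon)/\theta(\varepsilon)\to1$ in $\mathbf P_\pi$-probability.*

The next result also covers chains whose blanket time does not concentrate. Their fine structure enters only through the deterministic functions of Theorem 1.1.

**Theorem 1.3.** *For $0<\eta<\varepsilon\wedge(1-\varepsilon)$ there are $J<\infty$ and $\alpha>0$ with the following property. For every chain there is a partition of $V$ into at most $J$ sets $A_i$, with points $o_i\in A_i$, such that the times*
$$\hat\tau(\varepsilon')=\inf\{t\ge\alpha t_{\rm bl}(\varepsilon):\ m_{A_i,o_i}(L_t(o_i))\ge\varepsilon't\ \text{ for all }i\}$$
*satisfy $\mathbf P_\pi\big(\hat\tau(\varepsilon-\eta)\le\tau_{\rm bl}(\varepsilon)\le\hat\tau(\varepsilon+\eta)\big)\ge1-\eta$.*

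Finally, mean hitting times can take the place of the resistance metric in scaling limits. Let $X^n$ be chains started from $\rho_n$, with time already rescaled.

**Assumption 1.** The spaces $(V_n,\kappa_n)$ embed isometrically in a compact metric space $(E,d)$, and converge there in the Hausdorff sense to a compact set $K$ with at least two points. Moreover, $\rho_n\to\rho$, the $\pi_n$ converge weakly to a measure $\pi$ with support $K$, and $H_n(x_n,y_n)\to H(x,y)$ whenever $x_n\to x$ and $y_n\to y$.

**Theorem 1.4.** *Under Assumption 1, $X^n$ converges in law, in the Skorohod topology, to a Feller process on $K$. This process is determined by $(H,\pi,\rho)$ and has mean hitting times $H$. Suppose also that the covering numbers $\mathcal N_n(r)$ of $(V_n,\kappa_n)$ satisfy*
$$\lim_{r\to0}\sup_n\int_0^r\sqrt{\log\mathcal N_n(u^2)}\,du=0.\tag{1.3}$$
*Then the limit has jointly continuous local times, and for every $\varepsilon\in(0,1)$ the variables $\tau^n_{\rm bl}(\varepsilon)$ converge in law to its $\varepsilon$-blanket time, which lies in $(0,\infty)$.*

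To prove Theorem 1.1 we reveal the path by sampling it at increasing Poisson rates. Near a typical point, the refinement from one rate to the next behaves like a branching process with the two parameters $g$ and $q$.

Several ingredients have a history. Taking $\mu$ to be the law of the extremal point comes from the majorizing measure theory of Fernique and Talagrand [18]; see [20] for a recent Bayesian treatment. The nested entropy constraints are those of Derrida's generalized random energy model [8]. Lemma 3.2 is a multiscale second moment argument in the tradition of [7]. We make no claim about cover times of non-reversible chains, discrete time, or efficient minimization over $\mu$.

Section 2 develops the sampling procedure, and Section 3 proves Theorem 1.1. Theorems 1.2–1.4 are proved in Section 4, and Section 5 gives examples. Constants $c,C$ are universal unless a dependence is indicated.

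## 2 Sampled paths

### 2.1 Local time estimates

We use the standard identity [1, Chapter 2]
$$\mathbf E_wL_{\tau_y}(x)=H(w,y)+H(y,x)-H(w,x)\le\kappa(w,y).\tag{2.1}$$
It shows that $L_{\tau_o}(x)$ is either zero or exponential with mean $\kappa(o,x)$. After $\tau_o$, the process $t\mapsto L_{\sigma_o(t)}(x)$ is compound Poisson, with rate $1/\kappa(o,x)$ and exponential jumps of mean $\kappa(o,x)$. So if $\kappa(o,x)\le D$, then from any initial state
$$\log\mathbf E\,e^{\lambda(L_{\sigma_o(t)}(x)-t)}\le2\lambda^2Dt+1\qquad\text{for }|\lambda|\le1/(2D).\tag{2.2}$$
By Jensen's inequality the same bound holds for averages over such $x$.

**Lemma 2.1.** *The function $m=m_{A,o}$ is non-decreasing and 1-Lipschitz, and $m(t)/t$ is non-decreasing with limit 1. If $A\cup\{o\}$ has diameter at most $D$, then from any initial state*
$$\mathbf P\Big(\big|\min_AL_{\sigma_o(t)}-m(t)\big|>a\Big)\le C\exp\Big(-c\min\Big\{\frac{a^2}{D(t+D)},\frac aD\Big\}\Big).$$

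*Proof.* Under $\mathbf P_o$ the field $L_{\sigma_o(t)}$ has stationary independent increments, so $L_{\sigma_o(t)}/t$ is a reverse martingale converging to 1. Since the minimum is concave, the claim on $m(t)/t$ follows.

Adding an independent non-negative field raises a minimum by at most the value of that field at the old minimizer. This gives the Lipschitz bound. Now split the path into the part before $\tau_o$ and $\lceil t/D\rceil$ independent blocks, each with local time at most $D$ at $o$. By the same observation and (2.2), the Doob martingale differences of the minimum have conditional exponential moments bounded at scale $D$. The initial part changes the mean by at most $D$. Bernstein's inequality finishes the proof. ∎

### 2.2 Marks and pieces

Until the end of Section 3, $A$ has diameter at most 1, $\mu$ is a probability measure on $A$, and $x,y\in\operatorname{supp}\mu$. We fix a small $\delta$ and take $T$ large. Terms $o(\cdot)$ refer to $T\to\infty$ and are uniform in everything except $\delta$.

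Attach to the path nested Poisson sets of *$k$-marks*, $k\ge0$, with intensity $e^k\sum_x\mu(x)\,dL_t(x)$. Then $G_k(x,y)$ is the mean local time at $y$ before the first $k$-mark, starting from $x$. The position of that mark has law $P_k(x,\cdot)$. The kernel $P_k$ preserves $\mu$, and $P_k^*$ is its analogue for the reversed chain. Averaging $G_k(x,x)\le\kappa(x,y)+G_k(y,x)$ over $y\sim\mu$ gives
$$g_k\le2,\qquad P_k(x,y)\vee P_k^*(x,y)\le2e^k\mu(y).\tag{2.3}$$
Also $g_k$ decreases in $k$, and $g_k\le e^{-k}/\mu(x)$.

Under $\mathbf P$ we start from $\mu$, count time 0 as a mark of every level, and stop at the $N$-th later 0-mark, where $1\le N\le T$. Write $L$ for the final local time field, so that $\mathbf EL(x)=N$. The variable $\sum\mu(x)L(x)$ has law Gamma$(N)$. Comparing it with the same average at the times $\sigma_v(N\pm T^{4/5})$ and using (2.2), we get
$$\mathbf P(|L(v)-N|>T^{4/5})\le Ce^{-cT^{3/5}},\qquad v\in A.\tag{2.4}$$
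In particular $\mathbf E|L(v)-N|=2\mathbf E(N-L(v))_+=o(T)$.

Let $\mathcal F_k$ be generated by the ordered list of positions of the $k$-marks, together with the lowest level of each. The $k$-marks cut the path into *$k$-pieces* $I$. Given $\mathcal F_k$, these are independent, and the law $\mathbf P_I$ of a piece depends only on its endpoints $(a,b)$. The local time $L_I(x)$ of the piece has mean $\ell_x(I)=\ell_x(a,b)$, as in (1.2).

Starting from $x$, the local time at $x$ before the first $k$-mark is exponential. It is independent of the position of that mark and of the path after it. Therefore
$$L_I(x)\text{ is exponential with mean }g_k\text{ with probability }\ell_x(I)/g_k,\text{ and is zero otherwise}.\tag{2.5}$$
Put
$$Y_k(x)=\mathbf E[L(x)\mid\mathcal F_k]=\sum_I\ell_x(I).$$
The marks at $x$ determine $L(x)$, so $Y_k(x)\to Y_\infty(x)=L(x)$ almost surely.

For a function $\xi$ of endpoints, write $\nu_k[\xi]=e^k\sum_{a,b}\mu(a)P_k(a,b)\xi(a,b)$. Let $\mathbb P^x$ be the law of a two-sided marked path made of the chain and an independent reversed chain, both started from $x$. Let $I_k$ be its $k$-piece containing time 0. Time reversal gives the Palm formula
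$$\nu_k\Big[\mathbf E_I\int\varphi(I,s)\,dL_s(x)\Big]=\mathbb E^x\varphi(I_k,0)\tag{2.6}$$
for functionals of a marked piece and a time in it. In particular, $\nu_k$ weighted by $\ell_x$ is $P_k^*(x,\cdot)\otimes P_k(x,\cdot)$. Hence $\nu_k[\ell_x]=1$, $\nu_k[\ell_x^2]=q_k\le g_k$, and
$$\nu_k[|\ell_x-\ell_y|]\le d_k(x,y):=\|P_k(x,\cdot)-P_k(y,\cdot)\|_1+\|P_k^*(x,\cdot)-P_k^*(y,\cdot)\|_1.\tag{2.7}$$

When $x$ and two levels $k<k'$ are fixed, we write $\ell=\ell_x$, use $g,q,\omega$ for level $k$ and $g',q',\omega'$ for level $k'$, and put $\Delta=g-g'$. Let $S=\sum_J\ell(J)$, where $J$ runs over the $k'$-pieces inside a $k$-piece $I$. If $\varphi_J$ is a fixed function of the sequence of $k'$-pieces that follow $J$ in $I$, then
$$\mathbf E_I\sum_{J<J'}\ell(J)\ell(J')\varphi_{J'}=\Delta\,\mathbf E_I\sum_J\ell(J)\varphi_J.\tag{2.8}$$
To see this, replace each $\ell(J)$ by $L_J(x)$ and apply the Markov property at the visits to $x$. From $x$, the mean local time at $x$ between the first $k'$-mark and the first $k$-mark is $\Delta$, even conditionally on the position $b$ of the latter. Both sides therefore equal $\Delta\ell(I)\mathbf E_x[\varphi\mid b]$.

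### 2.3 Typical points

Let $k^+=k+\lceil k^{2/3}\rceil$. Call $x$ *typical* if
$$\sum_y(P_{k^+}+P^*_{k^+})(x,y)\,d_k(x,y)\le\tfrac14e^{-\sqrt k}\qquad\text{for all integers }k\ge h_0.$$

**Lemma 2.2.**

1. *The typical points have $\mu$-measure $1-o(1)$.*
2. *For $k\ge h_0$, every set of typical points contains an $e^{-\sqrt k}$-net for $d_k$ of size at most $4e^{k^+}$.*
3. *If $x$ is typical, then $\omega_{k_j}\le h_j^{-1/7}r_j$ for all $j$.*

*Proof.* (1) Put $P=P_{k^+}$, $R=P_k$ and $p=e^{k-k^+}$, so that $R=pP+(1-p)PR$. Let $\mathcal I(R)=\sum_x\mu(x)\mathrm{KL}(R(x,\cdot)\|\mu)$, where $\mathrm{KL}$ is relative entropy. By convexity and (2.3),
$$\sum_{x,y}\mu(x)P(x,y)\,\mathrm{KL}\big(R(y,\cdot)\|PR(x,\cdot)\big)=\mathcal I(R)-\mathcal I(PR)\le p\,\mathcal I(P)\le3kp.$$
Also $\|PR(x,\cdot)-R(x,\cdot)\|_1\le2p$. Apply Pinsker's inequality, repeat the argument for the reversed chain, and use $\mu(x)P(x,y)=\mu(y)P^*(y,x)$. The $\mu$-average of the sum defining typicality is then at most $C\sqrt{kp}$. Markov's inequality and a sum over $k\ge h_0$ give the claim.

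(2) The closed $d_k$-ball of radius $\frac12e^{-\sqrt k}$ about a typical $x$ has $P_{k^+}(x,\cdot)$-measure at least $1/2$. By (2.3), its $\mu$-measure is at least $\frac14e^{-k^+}$. Take a maximal separated subset.

(3) Let $k'=k^+$ and $v=2g-q$. By (2.8), $\nu_k[\mathbf E_IS^2]=q'+2\Delta\le2g$. Hence $\nu_k[\operatorname{Var}_IS]=v-v'$, and $v$ decreases with the level. By (2.6) and Cauchy–Schwarz,
$$\mathbb E^x|\ell(I_k)-\ell(I_{k'})|\le\nu_k\Big[\mathbf E_I\Big(S|\ell(I)-S|+\sum_J\ell(J)(S-\ell(J))\Big)\Big]\le\sqrt{2g(v-v')}+2\Delta.$$

If the first $k'$-mark is at $y$, the first $k$-mark has law $p\delta_y+(1-p)P_k(y,\cdot)$. The same holds backwards in time. By typicality, the joint law of the endpoints of $I_k$ and of $I_{k'}$ is within $e^{-\sqrt k}$, in $\ell^1$, of the product of its marginals. It follows that
$$\omega\le2\mathbb E^x|\ell(I_k)-q'|\le2\sqrt{2g(v-v')}+4\Delta+2ge^{-\sqrt k}.$$
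The interval $[h_j,h_{j+1})$ contains at least $\delta h_j^{1/3}/4$ consecutive steps $k\to k^+$. Along them, $(v-v')+\Delta$ sums to at most $3r_j$. At one of these steps $\omega\le C\delta^{-1/2}h_j^{-1/6}r_j$. ∎

### 2.4 One-step estimates

We need approximations whose failure probabilities survive a union bound over $e^{2h_j}$ points. The next lemma obtains these from bounds in mean.

**Lemma 2.3.** *If $0\le\xi\le\ell_x$ and $\nu_k[\xi]\le e^{-2\beta}$ with $\beta\ge1$, then*
$$\mathbf P\Big(\beta\sum_I\xi(I)>Y_k(x)+ag_k\Big)\le2e^{\beta-a}.$$

*Proof.* Let $I^1,I^2,\dots$ be the successive $k$-pieces of the unstopped path that visit $x$. Put $W_n=\exp(\beta\xi(I^n)/\ell_x(I^n)-1)$. By convexity and (2.5),
$$\mathbf E\exp\Big(g_k^{-1}\sum_I\big(\beta\xi(I)-\ell_x(I)\big)\Big)\le\sum_{n\ge0}\mathbf E[W_1\cdots W_n].$$
Apply the strong Markov property at the first visit to $x$ in each $I^n$. It shows that the pairs (end of $I^n$, start of $I^{n+1}$) are i.i.d. So the endpoints of $(I^n)_{n\ge2}$ form a stationary 1-dependent sequence. By the ergodic theorem, its marginal is $\nu_k$ weighted by $\ell_x$. Thus
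$$\mathbf EW_n^2\le e^{-2}(1+e^{2\beta}\nu_k[\xi])\le2e^{-2},\qquad n\ge2.$$
Separating odd and even indices by Cauchy–Schwarz bounds the series by $1+e^{\beta-1}\sum_{n\ge0}(\sqrt2/e)^n\le2e^\beta$. Markov's inequality concludes. ∎

For levels $k<k'\le\infty$, write
$$\Lambda(\lambda)=-\log\mathbf E[e^{-\lambda Y_{k'}(x)}\mid\mathcal F_k]=-\sum_I\log\mathbf E_Ie^{-\lambda S},$$
where $S=L_I(x)$ if $k'=\infty$. The following lemma is the source of the function $F$.

**Lemma 2.4.** *Let $x$ be typical, $k=k_j$ and $k'=k_{j+1}$. On an $\mathcal F_k$-measurable event of probability at least $1-e^{-5h_j}$, for all $B$ and all $0<\lambda\le B/r_j$,*
$$\Big|\frac{\Lambda(\lambda)}\lambda-Y_k(x)F_j(\lambda)\Big|\le\frac{C_B\lambda r_j}{\log h_j}\big(Y_k(x)+r_jh_j\big).$$

*Proof.* Let $\vartheta(u)=(1-e^{-u})/u$, which is 1-Lipschitz, and let $\vartheta'=\vartheta(\lambda q')$. Put $\varphi_J=\exp(-\lambda\sum_{J'>J}\ell(J'))$. Telescoping gives
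$$U:=\frac{1-\mathbf E_Ie^{-\lambda S}}\lambda=\mathbf E_I\sum_J\ell(J)\vartheta(\lambda\ell(J))\varphi_J,\qquad 1-\varphi_J=\lambda\sum_{J'>J}\ell(J')\vartheta(\lambda\ell(J'))\varphi_{J'}.$$
Define $W=\mathbf E_I\sum_J\ell(J)\varphi_J$ and
$$\xi_0=\ell(I)|\ell(I)-q|,\quad \xi_1=\mathbf E_I\sum_J\ell(J)|\ell(J)-q'|,\quad \xi_2=\mathbf E_I\sum_{J<J'}\ell(J)\ell(J')|\ell(J')-q'|.$$
The first telescoping identity gives $|U-\vartheta'W|\le\lambda\xi_1$. The second, with (2.8), gives $|\ell(I)-(1+\lambda\Delta\vartheta')W|\le\lambda^2\xi_2$. Hence
$$|U-u\,\ell(I)|\le\lambda\xi_1+\lambda^2\xi_2,\qquad\text{where }u=\frac{\vartheta'}{1+\lambda\Delta\vartheta'}.$$

The function $\Phi(\alpha,u)=-\alpha^{-1}\log\max\{e^{-\alpha},1-\alpha u\}$ is Lipschitz on $[0,B]\times[0,1]$, and $F_j(\lambda)=\Phi(\lambda q,u)$. Since $\mathbf E_Ie^{-\lambda S}\ge e^{-\lambda\ell(I)}$, we have
$$-\lambda^{-1}\log\mathbf E_Ie^{-\lambda S}=\ell(I)\,\Phi\big(\lambda\ell(I),U/\ell(I)\big).$$
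This differs from $\ell(I)F_j(\lambda)$ by at most $C_B\lambda r_j\xi(I)$, where
$$\xi=\tfrac13\big(\xi_0/r_j+\xi_1/r_j+\xi_2/r_j^2\big)\le\ell.$$

Now $\nu_k[\xi_0]=\omega$ and $\nu_k[\xi_1]=\omega'$. Also $\nu_k[\xi_2]\le g\omega'$, by (2.6) and the Markov property of the reversed path at its first $k'$-mark. Lemma 2.2(3) therefore gives $\nu_k[\xi]\le h_j^{-1/7}$. Since $\xi$ does not depend on $\lambda$, it remains to apply Lemma 2.3 with $\beta=\frac1{14}\log h_j$ and $a=7h_j$. ∎

The last lemma of this section is a conditional form of the bounds of Chernoff and Cramér.

**Lemma 2.5.** *Let $k<k'\le\infty$.*

1. *The variable $\hat\chi=\sup_{\lambda\ge0}(\Lambda(\lambda)-\lambda Y_{k'}(x))$ satisfies $\mathbf P(\hat\chi>a\mid\mathcal F_k)\le e^{-a}$.*
2. *If $\chi\ge0$, $\bar\lambda,a>0$ and $a^2\ge4\bar\lambda^2g_kY_k(x)e^{\bar\lambda g_k}$, then*
$$\mathbf P\Big(Y_{k'}(x)\le\sup_{0<\lambda\le\bar\lambda}\frac{\Lambda(\lambda)-\chi}\lambda+\frac{\chi+a}{\bar\lambda}\ \Big|\ \mathcal F_k\Big)\ge\tfrac12e^{-\chi-a}.$$

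*Proof.* The events $\{Y_{k'}<(\Lambda(\lambda)-a)/\lambda\}$ are nested, and each has conditional probability at most $e^{-a}$. This proves (1).

For (2), take the largest $\lambda\in[0,\bar\lambda]$ with $\Lambda(\lambda)-\lambda\Lambda'(\lambda)\le\chi$, and tilt the conditional law by $e^{-\lambda Y_{k'}}$. Either this inequality is an equality or $\lambda=\bar\lambda$. In both cases the tilted mean $\Lambda'(\lambda)$ is at most the displayed supremum plus $\chi/\bar\lambda$.

By (2.5), $\mathbf E_IS^2\le2g_k\ell(I)$, so the tilted variance is at most $2g_kY_ke^{\lambda g_k}$. Thus $|Y_{k'}-\Lambda'(\lambda)|\le a/\bar\lambda$ with tilted probability at least $1/2$. On this event, the original law has density at least $e^{-\chi-a}$ with respect to the tilted one. ∎

## 3 Asymptotics of the minimal local time

Since $0\le F\le1$, the map $\mathcal R_j$ is non-decreasing and 1-Lipschitz in $z$, and is at most $z$. It is also convex and homogeneous of degree one in $(z,\chi)$. Hence $\psi_x$ is convex, non-decreasing and 1-Lipschitz. Multiplying the entropy bounds $h_j$ in its constraints by $u$ turns $\psi_x(t)$ into $u\psi_x(t/u)$. For $u=1+O(\delta)$ and $t\le T$, this is a change of $O(\delta T)$.

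Define
$$s_j=\sqrt{r_jh_j/T},\qquad \Sigma(x)=\sum_js_j,\qquad \gamma(x)=\sum_{i\ge0}\sqrt{2^ig_{2^i}}.$$
The quantity $\gamma$ depends on $\mu$, but not on $\delta$ or $T$. We have
$$\bar\lambda_jr_j=\delta^{-5}s_j,\qquad h_j/\bar\lambda_j=\delta^5Ts_j,\qquad \sqrt T\,\Sigma\le C\delta^{-1}(\gamma+1).\tag{3.1}$$

We shall prove the following more precise form of Theorem 1.1.

**Proposition 3.1.** *Let $o\in A$ and $t\in[0,T]$. Let $U\subseteq\operatorname{supp}\mu$ satisfy $\mu(U)\ge1/T$.*

*(a) With $\mathbf P_o$-probability $1-o(1)$, every typical $x$ satisfies $L_{\sigma_o(t)}(x)\ge\psi_x(t)-C\delta T$.*

*(b) If $U$ consists of typical points, then $m_{U,o}(t)\le\sum_x\mu(x\mid U)\psi_x(t)+C\delta T$.*

*(c) If $\gamma\ge\delta^{-2}\sqrt T$ on $U$, then $m_{U,o}(T)\le C\delta T$.*

We first work with the stopped field $L$ of Section 2.2.

### 3.1 Lower bound

We show that, with $\mathbf P$-probability $1-o(1)$,
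$$L(x)\ge\psi_x(N)-C\delta T\qquad\text{for all typical }x.\tag{3.2}$$
If $\Sigma(x)\ge2\delta^{-6}$, the choice $\chi_j=\delta h_j/2$ and (3.1) give $\psi_x(N)=0$. So we need only consider the set $A'$ of typical points with $\Sigma<2\delta^{-6}$.

**Nets.** The *$j$-type* of $x\in A'$ records, for each $i\le j$, the level $k_i$ and the numbers $g_{k_i},q_{k_i},r_i$ rounded down to multiples of $h_i^{-3}$. There are at most $h_j^{11(j+1)}=e^{o(h_j)}$ such types. In each type, choose a net at level $k_j$ by Lemma 2.2(2). This gives a set $A_j\subseteq A'$ with $|A_j|\le e^{(1+2\delta)h_j}$, and a map $p_j:A'\to A_j$ that preserves the $j$-type and satisfies
$$d_{k_j}(x,p_jx)\le e^{-\sqrt{h_j}}.$$
Once $e^{h_j}\ge|A|$, we take $p_j$ to be the identity.

For $x\in A'$, put $y_j=x$ for large $j$, and $y_j=p_jy_{j+1}$ in general. Then $y_j$ has the $j$-type of $x$, and it determines $y_0,\dots,y_{j-1}$. Let $\chi_j$ be the variable $\hat\chi$ of Lemma 2.5 for the point $y_{j+1}$ and the levels $k_j<k_{j+1}$.

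**A good event.** With probability $1-o(1)$, the following four statements hold for all $x\in A'$ and all $j$.

1. $Y_{k_0}(y_0)\ge N-2T^{4/5}$.
2. The estimate of Lemma 2.4 holds at $y_{j+1}$ for step $j$.
3. $Y_{k_j}(y_{j+1})\ge(1-2h_j^{-1/2})Y_{k_j}(y_j)-Cr_j\sqrt{h_j}$.
4. $\sum_{i\le j}\chi_i\le(1+9\delta)h_j$.

For the first, use (2.4), conditional Jensen for the function $(N-T^{4/5}-\,\cdot\,)_+$, and $|A_0|\le e^{2\sqrt T}$. The second follows from $|A_{j+1}|\le e^{2h_j}$. For the third, use the same union bound, (2.7), and Lemma 2.3 with $\xi=(\ell_{y_j}-\ell_{y_{j+1}})_+$ and $\beta=\sqrt{h_j}/2$.

For the fourth, Lemma 2.5(1) gives $\mathbf E[e^{(1-\delta)\chi_i}\mid\mathcal F_{k_i}]\le1/\delta$. The probability of a failure at stage $j$ is therefore at most
$$|A_{j+1}|\,\delta^{-j-1}e^{-(1-\delta)(1+9\delta)h_j}\le e^{-\delta h_j}.$$

**Iteration.** Work on the good event, and suppose that $Y_{k_j}(y_j)\ge z$ with $z\in[0,T]$. Since $r_jh_j\le C_\delta T$, statement 3 gives
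$$Y_{k_j}(y_{j+1})\ge z':=(z-C_\delta Th_j^{-1/2})_+.$$
The parameters of $y_{j+1}$ at step $j$ differ from those of $x$ by at most $h_j^{-3}\le r_j/h_j$, and $F$ is locally Lipschitz. Put $\epsilon_j=C_\delta s_j/\log h_j$, and let $F_j$ and $\bar\lambda_j$ refer to $x$. Statement 2 gives, for $\lambda\le\bar\lambda_j$,
$$\Lambda(\lambda)/\lambda\ge Y_{k_j}(y_{j+1})\big(F_j(\lambda)-\epsilon_j\big)-\epsilon_jT.$$
Because $\Lambda\ge0$, this remains true with $z'$ in place of $Y_{k_j}(y_{j+1})$. By the definition of $\chi_j$,
$$Y_{k_{j+1}}(y_{j+1})\ge\mathcal R_j(z,\chi_j)-C_\delta Th_j^{-1/2}-2\epsilon_jT.$$
These errors sum to $o(T)$, and $\mathcal R_j$ is 1-Lipschitz. Hence $L(x)\ge\lim z_j-o(T)$, where $z_0=N$ and $z_{j+1}=\mathcal R_j(z_j,\chi_j)$. Statement 4 now yields (3.2). ∎

### 3.2 Upper bound

We change the law of the path so that a chosen point has small local time. We then show that the change cannot be detected when the point is chosen at random.

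A *scheme* for $x$ consists of deterministic levels $h_0\le n_0<\dots<n_l\le\infty$ and $\mathcal F_{n_i}$-measurable thresholds $w_i\le\infty$ such that
$$\prod_{i\le j}\mathbf P\big(Y_{n_{i+1}}(x)\le w_i\mid\mathcal F_{n_i}\big)\ge e^{-(1-\delta)n_j},\qquad j<l.\tag{3.3}$$
Put $f_i=\exp(-n_i^3(Y_{n_{i+1}}(x)-w_i)_+)$, and let $\mathbf Q_x$ be the probability measure with density
$$Z(x)=\prod_{i<l}\frac{f_i}{\mathbf E[f_i\mid\mathcal F_{n_i}]}$$
with respect to $\mathbf P$. Write $Z_k(x)=\mathbf E[Z(x)\mid\mathcal F_k]$. Then $Z_{n_0}=1$, and $Z_k\le e^{(1-\delta)n_j}$ for $k\le n_{j+1}$. Together with (2.4), this shows that with $\mathbf Q_x$-probability $1-o(1)$,
$$Y_{n_0}(x)\le N+o(T)\qquad\text{and}\qquad Y_{n_{i+1}}(x)\le w_i+2n_i^{-2}\quad\text{for all }i.\tag{3.4}$$

**Lemma 3.2.** *Suppose that $\mu(U)\ge1/T$ and that a scheme is given for each $x\in U$. Then $\sum_x\mu(x\mid U)\mathbf Q_x$ is within $o(1)$ of $\mathbf P$ in total variation. Consequently,*
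$$\mathbf E\big[T\wedge\min_UL\big]\le\sum_x\mu(x\mid U)\,\mathbf Q_x[T\wedge L(x)]+o(T).$$

*Proof.* Let $\mu'=\mu(\cdot\mid U)$, so that $\mu'\le T\mu$, and consider the martingale $\bar Z_k=\sum\mu'(x)Z_k(x)$. It equals 1 up to level $\lceil h_0\rceil$. Fix $k\ge h_0$, so that $T\le k^2$.

Given $\mathcal F_k$, the lists of $(k+1)$-marks in the different $k$-pieces are independent. Put $S_I(x)=\mathbf E[L_I(x)\mid\mathcal F_{k+1}]$ and $S_I(\mu)=\sum\mu(x)S_I(x)$. Resample the piece $I$, and denote the new quantities by primes.

If $n_i\le k<n_{i+1}$, then $Z_{k+1}(x)$ is an $\mathcal F_k$-measurable multiple of $\mathbf E[f_i\mid\mathcal F_{k+1}]$. Removing the old contribution of $I$ can only increase $f_i$. Adding a new contribution $u$ multiplies $f_i$ by at least $1-k^3u$. Therefore
$$Z'_{k+1}(x)\ge Z_{k+1}(x)\big(1-k^3S_I'(x)\big).$$
For other values of $k$ this inequality is trivial. Now use the Efron–Stein inequality in the form $\operatorname{Var}f\le\sum_I\mathbf E(f-f')_+^2$, together with $Z_{k+1}\le e^{(1-\delta)k}$. We obtain
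$$\mathbf E(\bar Z_{k+1}-\bar Z_k)^2\le k^6Te^{(1-\delta)k}\sum_x\mu'(x)\,\mathbf E\Big[Z_k(x)\sum_IS_I(\mu)S_I(x)\Big].$$

Split $S_I(\mu)\le b+(S_I(\mu)-b)_+$ with $b=k^2e^{-k}$. By (2.3), $L(x)$ is stochastically dominated by twice a Gamma$(N)$ variable. So the first part contributes to the sum over $x$ at most
$$b\max_x\mathbf E[Z_k(x)L(x)]\le b\Big(k^3+e^k\max_x\mathbf E(L(x)-k^3)_+\Big)\le2k^5e^{-k}.$$
For the second part, note that the variables $\alpha_I=\sum\mu(x)L_I(x)$ are exponential with mean $e^{-k}$. They are independent of the number of pieces, whose mean is $Ne^k$. By Jensen's inequality, the second part contributes at most
$$Te^k\cdot Ne^k\,\mathbf E[\alpha_I(\alpha_I-b)_+]\le Ck^6e^{-k^2}.$$
Thus $\mathbf E(\bar Z_{k+1}-\bar Z_k)^2\le Ck^{13}e^{-\delta k}$, and the sum over $k\ge h_0$ is $o(1)$. ∎

It remains to construct schemes. We begin with points at which the fluctuations are very large.

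**Lemma 3.3.** *If $\gamma(x)\ge\delta^{-2}\sqrt T$, there is a scheme with $\mathbf Q_x[T\wedge L(x)]\le5\delta T$.*

*Proof.* Put $u_i=2^ig_{2^i}/T$ for $2^i\ge h_0$. The other terms of $\gamma$ sum to $O(T^{1/4})$, so $\sum\sqrt{u_i}\ge\delta^{-2}/2$.

*Case 1: some $u_i\ge1/\delta$.* Let $k=2^i$ and $g=g_k$, and condition on $\mathcal F_k$. By (2.5), the event that $L_I(x)\le\delta g$ for every piece has probability
$$\prod_I\big(1-e^{-\delta}\ell(I)/g\big)\ge(\delta/2)^{Y_k/g}.$$
Given this event, $L(x)$ has mean at most $\delta Y_k$. If $Y_k\le2T$, then $Y_k/g\le2\delta k$, and so $\mathbf P(L(x)\le4\delta T\mid\mathcal F_k)\ge e^{-k/2}$. Take $n_0=k$ and $n_1=\infty$, with $w_0=4\delta T$ if $Y_k\le2T$ and $w_0=\infty$ otherwise. The claim follows from (3.4).

*Case 2: all $u_i<1/\delta$.* Call $i$ good if $u_{i'}\le2^{(i'-i)/2}u_i$ for all $i'\ge i$. For any $i$, a maximizer of $2^{-i'/2}u_{i'}$ over $i'\ge i$ is good. Hence the good indices carry a fixed fraction of $\sum\sqrt{u_i}$. Select finitely many of them, at mutual distances at least 4, with $\sum\sqrt{u_i}\ge c\delta^{-2}$. Our levels are the corresponding numbers $2^i$, followed by $\infty$.

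Let $k=2^i<k'$ be consecutive levels. Then $g'\le g/4$, so (2.8) and (2.5) give $\operatorname{Var}_IS\ge g\ell(I)/2$ and $\mathbf E_IS^3\le6g^2\ell(I)$. Taylor expansion for small $\lambda g$, and concavity of $\Lambda$ for the other values, yield
$$\Lambda(\lambda)/\lambda\le Y_k\big(1-c\min\{\lambda g,1\}\big).$$
Suppose that $Y_k\in[\delta T,2T]$. Apply Lemma 2.5(2) with $\chi=k/8$, $a=k^{2/3}$ and $\bar\lambda=\delta^{-2}\sqrt{k/(Tg)}$; its hypothesis holds because $\bar\lambda g\le\delta^{-3}$. Let $w$ be the threshold it provides. Then
$$w\le Y_k-c\min\{Y_k,\sqrt{Y_kgk}\}+\delta^2\sqrt{u_i}\,T\le Y_k-c'\delta^{3/2}\sqrt{u_i}\,T.$$
From the first of our levels at which $Y_k\notin[\delta T,2T]$ onwards, use infinite thresholds. Condition (3.3) holds, as the levels grow geometrically.

The available decrements total at least $c\delta^{-1/2}T>2T$. So on the event (3.4), $Y$ falls below $\delta T$ at one of our levels before it exceeds $2T$. From that level on, the conditional laws of $\mathbf Q_x$ and $\mathbf P$ agree, and $L(x)$ has conditional mean at most $\delta T$. ∎

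**Lemma 3.4.** *If $x$ is typical and $\gamma(x)<\delta^{-2}\sqrt T$, there is a scheme with $\mathbf Q_x[T\wedge L(x)]\le\psi_x(N)+C\delta T$.*

*Proof.* By (3.1), $\Sigma\le C\delta^{-3}$. Choose numbers $\chi_j$ with $\sum_{i\le j}\chi_i\le(1-2\delta)h_j$, and a finite $l$, such that the recursion started from $z_0=N$ has $z_l\le\psi_x(N)+C\delta T$.

Take $n_j=k_j$ for $j\le l$. If $Y_{k_j}\le2T$, let $w_j$ be the threshold of Lemma 2.5(2) with parameters $\chi_j$, $\bar\lambda_j$ and $a=h_j^{2/3}$. The hypothesis holds because its right-hand side is at most $C_\delta h_j$. Otherwise let $w_j=\infty$. Since $\sum_{i\le j}(h_i^{2/3}+1)=o(h_j)$, condition (3.3) is satisfied.

We have $Z_{k_j}\le e^{2h_j}$, so the estimates of Lemma 2.4 hold for all $j$ with $\mathbf Q_x$-probability $1-o(1)$. On this event and (3.4), as long as $Y_{k_j}\le2T$,
$$Y_{k_{j+1}}\le\mathcal R_j(Y_{k_j},\chi_j)+2\delta^5Ts_j+C_\delta Ts_j/\log h_j+2k_j^{-2}.$$
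The errors total at most $C\delta^2T+o(T)$. By induction the bound $2T$ is never exceeded, and $Y_{k_l}\le z_l+\delta T$. Finally, $\mathbf Q_x[L(x)\mid\mathcal F_{k_l}]=Y_{k_l}$, and Jensen's inequality concludes. ∎

### 3.3 Proof of Theorem 1.1

*Proof of Proposition 3.1.* We may assume $t\ge2\delta T$.

For (a), start from $o$. The local time at $o$ before the first 0-mark has mean at most 2. By (2.3), the law of the path after that mark has density at most 2 with respect to $\mathbf P$. Take $N=\lfloor t-\delta T\rfloor$. By (2.4), with probability $1-o(1)$ the next $N$ marks of level 0 occur before $\sigma_o(t)$. Now apply (3.2).

For (b), start from $\mu$ and take $N=\lfloor t\rfloor$. By (2.4), with probability $1-o(1)$ the stopped path contains the segment from $\tau_o$ to $\sigma_o(N-\delta T)$. By (2.2), truncating the minimum on this segment at $T$ changes its mean by $O(\sqrt T)$. Since $m_{U,o}$ is 1-Lipschitz,
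$$m_{U,o}(t)\le\mathbf E[T\wedge\min_UL]+2\delta T.$$
Lemmas 3.2–3.4 give (b). Taking $t=T$ and using only Lemmas 3.2 and 3.3 gives (c). ∎

*Proof of Theorem 1.1.* For any $\mu$, apply (b) to the set of all typical points. This gives $m_{A,o}(t)\le\sum\mu(x)\psi_x(t)+C\delta T$.

Conversely, let $x_*$ be a minimizer of $L_{\sigma_o(t)}$ on $A$, and let $\mu$ be its law under $\mathbf P_o$. With probability $1-o(1)$, the point $x_*$ is typical and the event in (a) holds. Taking expectations gives $m_{A,o}(t)\ge\sum\mu(x)\psi_x(t)-C\delta T$. ∎

## 4 Blanket time-scaling and convergence

In Sections 4.1 and 4.2 we rescale time so that $V$ has diameter exactly 1. Then $1/2\le t_{\rm hit}\le1$. We write $m=m_{V,o}$.

### 4.1 Proof of Theorem 1.2

To pass from minimal local times to blanket times, we must know that $m(t)/t$ has no long flat stretches.

**Lemma 4.1.** *For $\varepsilon,\alpha\in(0,1/2]$ there are $c_1,T_1>0$, depending only on $\varepsilon$ and $\alpha$, with the following property. If $T\ge T_1$ and $p:=m(T)/T\in[\varepsilon,1-\varepsilon]$, then*
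$$m((1-\alpha)T)\le(p-c_1)(1-\alpha)T.$$

*Proof.* Let $\mu$ be the law of the minimizer of $L_{\sigma_o(T)}$. We say "most $x$" for a set of $\mu$-measure $1-o(1)$. For each fixed $\delta$, Proposition 3.1(a) and Lemma 2.1 give
$$\psi_x(T)\le(p+C\delta)T\qquad\text{for most }x.\tag{4.1}$$

First take $\delta=\delta_1$, a small multiple of $\varepsilon$. Since $F$ is locally Lipschitz and $F(0,0,0)=1$, we have $1-F_j(\lambda)\le C\lambda r_j$. The choice $\lambda=\sqrt{h_j/(Tr_j)}$ then shows that step $j$ of the recursion lowers $z$ by at most $CTs_j$. So (4.1) forces $\Sigma(x)\ge c\varepsilon$. By (3.1), there is $\eta=\eta(\varepsilon)\le1/2$ such that
$$\gamma(x)\ge\delta_1^{-2}\sqrt{\eta T}\qquad\text{for most }x.$$
Apply Proposition 3.1(c) with $\eta T$ in place of $T$. Every set $U$ of such points with $\mu(U)\ge1/(\eta T)$ satisfies $m_{U,o}(\eta T)\le\varepsilon\eta T/2$.

Now take a much smaller $\delta$. The last bound and Proposition 3.1(a) at $t=\eta T$ show that $\psi_x(\eta T)\le(p\eta/2+C\delta)T$ for most $x$. Convexity of $\psi_x$ and (4.1) give
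$$\psi_x((1-\alpha)T)\le\big(p(1-\alpha)-\alpha p\eta/2+C\delta\big)T\qquad\text{for most }x.$$
Choose $\delta$ small compared with $\alpha\varepsilon\eta$, and apply Proposition 3.1(b). ∎

Iterating the lemma with $\alpha=1/2$ gives
$$\theta(\varepsilon')\le C(\varepsilon,\varepsilon')\,(\theta(\varepsilon)+1),\qquad \varepsilon,\varepsilon'\in(0,1).\tag{4.2}$$

Next note that $\sigma_o(u)=\sum\pi(x)L_{\sigma_o(u)}(x)$. Apply (2.2) and Lemma 2.1 along a geometric grid of values of $u$, and interpolate by monotonicity. From any initial state,
$$\mathbf P\big(|M_t-m(t)|>\eta t\text{ for some }t\ge R\big)\le C_\eta e^{-c_\eta R}.\tag{4.3}$$
By (4.2) and (4.3),
$$\mathbf P(\tau_{\rm bl}(\varepsilon)>R)\le C_\varepsilon e^{-c_\varepsilon R}\qquad\text{for }R\ge C_\varepsilon(\theta(\varepsilon)+1).\tag{4.4}$$

To deal with very small times, take $x,y$ with $\kappa(x,y)=1$. The stationary chain completes passages from one of these points to the other at total rate 2. Therefore
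$$\mathbf P_\pi(\tau_{\rm bl}(\varepsilon)\le\eta)\le2\eta.\tag{4.5}$$

Consider now a sequence of chains with $\theta=\theta(\varepsilon)\to\infty$, and fix $\alpha\in(0,1/2)$. By Lemma 4.1 there is $c_1>0$ such that eventually
$$m(t)\le(\varepsilon-c_1)t\ \text{ for }t\le(1-\alpha)\theta,\qquad m(t)\ge(\varepsilon+c_1)t\ \text{ for }t\ge(1+\alpha)\theta.$$
By (4.3), $\tau_{\rm bl}(\varepsilon)\le(1+\alpha)\theta$ with probability tending to 1, uniformly in the initial state. Also by (4.3), the probability that $\tau_{\rm bl}(\varepsilon)\in[R,(1-\alpha)\theta]$ is small for large fixed $R$.

It remains to exclude $[\eta,R]$. By (4.2), $\theta(\varepsilon')\to\infty$ for every $\varepsilon'$, so $m(u)\to0$ for each fixed $u$. Started from $o$, the chain visits a given $x$ before $\sigma_o(u)$ with probability at least $1-e^{-u}$. The strong Markov property gives
$$\mathbf E_xM_{\sigma_o(u)}\le\frac{m(2u)}{1-e^{-u}}\to0.$$
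For large $u$ we have $\sigma_o(u)\ge R$ with probability close to 1. Hence $M_R\to0$ in probability, which excludes $[\eta,R]$.

Together with (4.5), this proves $\tau_{\rm bl}(\varepsilon)/\theta\to1$ under $\mathbf P_\pi$. With (4.4) it also gives $t_{\rm bl}(\varepsilon)/\theta\to1$. Along sequences where $\theta$ stays bounded, so does $t_{\rm bl}(\varepsilon)$, again by (4.4). Both assertions of the theorem follow. ∎

### 4.2 Proof of Theorem 1.3

Put $T_*=1+\theta(1/2)$. By (4.2) and Theorem 1.2, $T_*$ is comparable to $t_{\rm bl}(\varepsilon)$, with constants depending only on $\varepsilon$.

**Lemma 4.2.** *For $\zeta\in(0,1)$, there is a partition of $V$ into at most $C(\zeta)$ sets $A_i$ with*
$$\sum_i\exp(-\zeta T_*/\operatorname{diam}A_i)\le\zeta.$$

*Proof.* If $T_*\ge\zeta^{-1}\log(1/\zeta)$, a single set suffices. So assume the contrary.

We claim that, for any $\mu$, the set $\{x:g_k\le\varrho\}$ is covered by at most $2\varrho e^k$ closed balls of radius $4\varrho$. Let $W$ be a maximal subset with mutual distances greater than $4\varrho$. Let $c_W(x,y)$ be the stationary rate of passages from $x$ to $y$ that avoid the rest of $W$.

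The metric $\kappa$ on $W$ is at most the effective resistance for the conductances $(c_W(x,y)+c_W(y,x))/2$; see [12]. Indeed, $1/\kappa(x,y)$ is the energy in this network of the function $\mathbf P_\cdot(\tau_x<\tau_y)$. Foster's theorem says that conductance times effective resistance sums to $|W|-1$ over the edges. Hence
$$\sum_{x\ne y}c_W(x,y)\le|W|/(2\varrho).$$
On the other hand, excursions from $x\in W$ that carry a $k$-mark occur at rate $1/g_k\ge1/\varrho$, if marks at $x$ count as trivial excursions. Those that avoid the rest of $W$ are disjoint as $x$ varies, so their total rate is at most $e^k$. Thus $|W|/\varrho\le|W|/(2\varrho)+e^k$, which proves the claim.

Apply Proposition 3.1(c) with a small universal $\delta$ and with $T$ a large multiple of $T_*$. Since $m(T)\ge T/2$, every $\mu$ gives mass at least $1/2$ to $\{\gamma\le C_1\sqrt{T_*}\}$, where $C_1$ is universal.

Let $\mathcal K$ be a set of $n=\lceil C_1\sqrt{32/\zeta}\,\rceil$ powers of two, all large in terms of $\zeta$. Put $\varrho_k=\zeta T_*/(32k)$, so that $\varrho_k\le1/2$ for $k\in\mathcal K$. If $\gamma(x)\le C_1\sqrt{T_*}$, then $g_k\le\varrho_k$ for some $k\in\mathcal K$. So for every $\mu$, half the mass is covered by a family consisting of at most $e^k$ balls of radius $4\varrho_k$ for each $k\in\mathcal K$.

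By the minimax theorem, some random family of this kind covers each point with probability at least $1/2$. Assign to each point a $k$ whose balls cover it with probability at least $1/(2n)$. Among the points assigned $k$, at most $2ne^k$ can have mutual distances greater than $8\varrho_k$. These points therefore split into at most $2ne^k$ sets of diameter at most $16\varrho_k$. The sum in the lemma is at most $2n\sum_{k\in\mathcal K}e^{-k}\le\zeta$. ∎

We can now prove the theorem. By Theorem 1.2, (4.4) and (4.5), there is $\alpha=\alpha(\varepsilon,\eta)$ such that
$$\mathbf P_\pi\big(\alpha t_{\rm bl}\le\tau_{\rm bl}(\varepsilon)\le t_{\rm bl}/\alpha\big)\ge1-\eta/2,\qquad t_{\rm bl}=t_{\rm bl}(\varepsilon).$$
Take the partition of Lemma 4.2, with $\zeta$ to be chosen, and any points $o_i\in A_i$. Write $m_i=m_{A_i,o_i}$.

For $u\ge CT_*$, start the chain from $o_i$. Each of the events $L_{\sigma_o(u)}(o_i)\le8u$ and $M_{\sigma_o(u)}\ge u/4$ has probability at least $3/4$. Hence $m_i(8u)\ge u/8$. So there is $R=C(\varepsilon,\eta)T_*$ with $m_i(R)\ge3t_{\rm bl}/\alpha$ for all $i$.

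Apply Lemma 2.1 to each $A_i$ on a grid in $[0,R]$ of mesh at most $\eta\alpha t_{\rm bl}/2$. If $\zeta$ is small in terms of $\varepsilon$ and $\eta$, then with probability at least $1-\eta/2$,
$$\big|\min_{A_i}L_t-m_i(L_t(o_i))\big|\le\eta\alpha t_{\rm bl}\qquad\text{for all }i\text{ and all }t\text{ with }L_t(o_i)\le R.$$
If $L_t(o_i)>R$, both terms are at least $2t_{\rm bl}/\alpha$. Since $M_t\le t$, it follows that
$$\big|M_t-\min_im_i(L_t(o_i))\big|\le\eta t\qquad\text{for }t\in[\alpha t_{\rm bl},t_{\rm bl}/\alpha].$$
This gives both inequalities of the theorem. ∎

### 4.3 Proof of Theorem 1.4

**An exit estimate.** Fix $r>0$ and $x\in V_n$. The set $\{\kappa_n(x,\cdot)\ge r\}$ contains an $r/2$-net of size at most $C_r$, uniformly in $n$ and $x$. By (2.1), from a point within $r/2$ of a net point $z$, the chain hits $z$ before $x$ with probability at least $1/2$. Excursions from $x$ that hit $z$ have rate at most $1/r$. So the chain leaves $B(x,r)$ before $\sigma_x(u)$ with probability at most $2C_ru/r$.

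By Chebyshev's inequality, $\sigma_x(u)\ge\frac u2\pi_n(B(x,u^2))$ with probability at least $1-8u$. These masses are bounded below uniformly for large $n$. Hence
$$\lim_{t\to0}\limsup_n\max_x\mathbf P_x^n\big(X^n\text{ leaves }B(x,r)\text{ by time }t\big)=0.\tag{4.6}$$

**Convergence of the chains.** By (2.1), the resolvent densities $\mathbf E_x^n\int e^{-\alpha t}dL_t^n(y)$ are 1-Lipschitz in $x$. By time reversal, which preserves $\kappa_n$, they are 1-Lipschitz in $y$. Their $\pi_n$-averages equal $1/\alpha$. So along a subsequence they converge uniformly and define a Markov resolvent $U_\alpha$ on $C(K)$.

By (4.6), $\alpha U_\alpha f\to f$ uniformly as $\alpha\to\infty$. Thus $U_\alpha$ belongs to a Feller process $X$. Convergence of the resolvents implies convergence of the semigroups and then of the processes [13, Theorems 1.6.1 and 4.2.11].

Put $\mathsf Hf=\int H(\cdot,y)f(y)\,\pi(dy)$. For a finite chain $\mathsf Q\mathsf Hf=f-\pi(f)$. This gives
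$$U_\alpha(\alpha\mathsf Hf-f+\pi(f))=\mathsf Hf,\qquad U_\alpha f=\mathsf H(\alpha U_\alpha f-f)+\text{constant},$$
and both identities pass to the limit. The generator of $X$ therefore has graph $\{(\mathsf Hf+c,\,f-\pi(f)):f\in C(K),\,c\in\mathbb R\}$. It does not depend on the subsequence, so the whole sequence converges.

Take $f\ge0$ with $\pi(f)=1$, supported in a closed ball $B$ about $y$. Dynkin's formula gives $\mathbf E_x\tau_B=\mathsf Hf(x)-\mathbf E_x\mathsf Hf(X_{\tau_B})$. Shrinking $B$ and using quasi-left-continuity yields $\mathbf E_x\tau_y=H(x,y)$.

**Local times.** The compound Poisson description in Section 2.1 and Doob's inequality give the classical bound (compare [4, 14])
$$\mathbf P\Big(\sup_t|L_t^n(x)\wedge R-L_t^n(y)\wedge R|>a\Big)\le2e^{-a^2/(4R\kappa_n(x,y))}.$$
By (1.3) and Dudley's chaining bound [18], the truncated local times are equicontinuous in probability, uniformly in time. Their total oscillation has mean at most $C\sqrt R$, where $C$ now depends on the sequence. Since $M_t^n\le t$, the truncation can be removed on bounded time intervals. We also get $m_n(t)\ge t-C\sqrt t$, so the variables $\tau^n_{\rm bl}(\varepsilon)$ are tight by (4.4).

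As in [6], let $f_{r,x}=(r-d(x,\cdot))_+$. The fields
$$\int_0^tf_{r,x}(X_s^n)\,ds\Big/\pi_n(f_{r,x})$$
converge jointly with $X^n$, locally uniformly in $(t,x)$. They are averages of $L^n_t$ over balls of radius $r$, so they approximate $L^n$ uniformly as $r\to0$. Consequently $X$ has jointly continuous local times $L$. Moreover, $(X^n,M^n)$ converges in law to $(X,M)$, where $M_t=\min_KL_t$ and the second coordinate converges locally uniformly.

Use an almost sure representation of this convergence. Since $K$ has at least two points, $M^n$ vanishes on an initial interval whose length does not tend to zero. Hence
$$\tau:=\inf\{t>0:M_t\ge\varepsilon t\}\le\liminf_n\tau_{\rm bl}^n(\varepsilon)\le\limsup_n\tau_{\rm bl}^n(\varepsilon)\le\tau':=\inf\{t:M_t>\varepsilon t\},$$
and $0<\tau<\infty$. It remains to prove that $\tau=\tau'$ almost surely.

**Continuity at $\varepsilon$.** Fix a ball $B=B(z,r)\ne K$ from a countable base. The non-zero continuous additive functional $L(z)$ is a local time at $z$, so Itô's excursion theory applies there. Let $\zeta$ be the time from $\tau_z$ to the start of the first excursion that leaves $B(z,r/2)$.

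Then $\zeta$ is a strictly increasing subordinator evaluated at an independent exponential time, so its law has no atoms. It is independent of the path with the interval $[\tau_z,\tau_z+\zeta]$ cut out. Let $\tilde M_s$ be the minimum over $K\setminus B$ of the local times of that shortened path.

Suppose that $\tau<\tau'$. Then $M_t-\varepsilon t$ has a local maximum with value 0 at $\tau$. Since $\int L_\tau\,d\pi=\tau>\varepsilon\tau$, some ball $B$ of the base has $\inf_BL_\tau>\varepsilon\tau$. For this ball $\tau>\tau_z$, and $M_t=\min_{K\setminus B}L_t$ near $\tau$. That minimum is constant on $[\tau_z,\tau_z+\zeta]$, but it is not constant immediately before $\tau$. So $\tau>\tau_z+\zeta$.

It follows that $\varepsilon\zeta$ is a local maximum value of $s\mapsto\tilde M_s-\varepsilon s$. A function on the line has only countably many such values, and $\zeta$ is atomless and independent of $\tilde M$. This event therefore has probability zero for each $B$. ∎

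## 5 Examples

### 5.1 Transitive chains

Suppose that a group acts transitively on $V$ and preserves the rates. For uniform $\mu$, the set of typical points is invariant and non-empty, so it is all of $V$. Also $\psi_x=\psi$ does not depend on $x$. Proposition 3.1 gives $|m(t)-\psi(t)|\le C\delta T$, and no minimization over $\mu$ is needed.

The constants in (1.1) correspond to two special cases of a single step, if we ignore the cutoff $\bar\lambda_j$.

- If $q=q'=0$, then $F=1/(1+\lambda\Delta)$, and the step is $z\mapsto(\sqrt z-\sqrt{\chi\Delta})_+^2$. This is the shape familiar from the Ray–Knight theorem. The complete graph has $\Delta\sim\kappa/2$ and $\chi\sim\log n$.
- If $q=g$ and $q'=g'=0$, then $F=\log(1+\lambda g)/(\lambda g)$. Lowering $z$ to $\varepsilon z$ then costs $\chi=(z/g)(\varepsilon-1-\log\varepsilon)$. The directed cycle has $g\sim\kappa$.

### 5.2 Scaling limits

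For a reversible chain,
$$2H(x,y)=\kappa(x,y)+\int\big(\kappa(y,z)-\kappa(x,z)\big)\,\pi(dz).$$
Assumption 1 then reduces to pointed Gromov–Hausdorff–Prokhorov convergence in the resistance metric. This is the setting used for critical random graphs in [2, 5, 17]. Theorem 1.4 needs no scale invariance of the limit to obtain convergence at every $\varepsilon$.

For a non-reversible example, let $\xi$ be a centred integer-valued variable whose support generates $\mathbb Z$. Assume it lies in the domain of normal attraction of a stable law of index $\alpha\in(1,2]$, with any skewness. Let $X^n$ jump by independent copies of $\xi/n$, at rate $n^\alpha$, on $n^{-1}\mathbb Z/\mathbb Z$. Then
$$H_n(x,y)=\sum_{-n/2<j\le n/2,\ j\ne0}\frac{1-e^{2\pi ij(x-y)}}{n^\alpha(1-\mathbf Ee^{2\pi ij\xi/n})}.$$
Each denominator converges as $n\to\infty$ and has real part at least $c|j|^\alpha$. So $H_n$ converges uniformly, and $\kappa_n(x,y)\le C|x-y|^{\alpha-1}$, with constants depending on $\xi$. Assumption 1 and (1.3) follow. The blanket times therefore converge, for every $\varepsilon$, to those of the stable process on the circle.
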